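\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\B}{\mathcal B}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\W}{\mathcal W}
\newcommand{\DD}{\mathbf D}
\newcommand{\M}{\overline M}
\newcommand{\CP}{\overline{\mathbb{CP}}{}^2}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Sol}{\operatorname{Sol}}

\begin{document}
\title[Signatures of instanton moduli spaces]{Modular forms and signatures of instanton moduli spaces on smooth $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
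\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a closed, oriented, simply connected smooth $4$-manifold with $b_+$ odd and at least $3$, and let $w\in H^2(X,\Z)$ be nonzero modulo $2$. Let $\M^w_\kappa(X)$ be the Uhlenbeck compactification of the moduli space of $SO(3)$-instantons of charge $\kappa$ with $w_2\equiv w$, for a generic metric. Our aim is to determine the signatures of these spaces.

Vafa and Witten \cite{VW} predicted that Euler numbers of instanton moduli spaces on $4$-manifolds are coefficients of modular forms. For closed manifolds, the invariants and the modularity theorems that have come out of this prediction belong to algebraic geometry; see \cite{Go}, \cite{TT}, \cite{GK}, \cite{AKL} and the survey \cite{GKMT}. On a smooth $4$-manifold there is no Gieseker compactification. Moreover the Euler number is not a bordism invariant, so it can depend on the metric, as Li and Qin point out in \cite{LQ}.

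G\"ottsche \cite{Go} found that on rational surfaces the signatures of the moduli spaces of sheaves also have modular generating functions. Assuming the Kotschick--Morgan conjecture, he expressed them through Donaldson invariants, and he proposed that such a relation holds for all simply connected algebraic surfaces. We will see that neither phenomenon needs a complex structure.

First we show that $\M^w_\kappa(X)$ is a Witt space, and that its intersection homology signature is a diffeomorphism invariant of $X$ (Corollary \ref{inv}). Our main result is that these invariants are given by a universal formula in the Donaldson invariants. If $\M^w_\kappa(X)$ has dimension $d$, then
\begin{equation}\label{introB}
\sign\M^w_\kappa(X)=D^w_X\big(P_{b_+,b_-,d}(p,\Omega)\big),
\end{equation}
where $p$ is the point class, $\Omega$ is the intersection form, and the polynomial $P$ depends only on $b_+,b_-,d$ (Theorem \ref{univ}). This holds for every $X$ as above.

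We then sum the series. Write $e,\sigma$ for the Euler number and signature of $X$, and $\chi=(e+\sigma)/4$. Assume that $X$ has simple type and that its basic classes satisfy $K^2=2e+3\sigma$. Witten's conjecture \cite{Wi} predicts this equation, and it is known for many manifolds without complex structure. Let $\DD^w_X$ be the Donaldson series, and suppose that $4$ divides $d$. Then (Theorem \ref{modular})
\begin{equation}\label{introC}
\sum_\kappa(-1)^{d/4}\sign\M^w_\kappa(X)\,q^{\kappa-e/24}
=\DD^w_X(0)\left[\frac{\eta(2\tau)^{10\chi+\sigma}}{\eta(\tau/2)^{8\chi}\,\eta(\tau)^{2\chi+\sigma}}\right]_w ,
\end{equation}
where $[\ ]_w$ keeps the terms with exponent in $-w^2/4-e/24+\Z$. The generating function is therefore a modular function. This gives, in a corrected form and for smooth $4$-manifolds, the relation proposed in \cite[Section 6]{Go}. We do not prove the hypothesis on basic classes, and we say nothing about Euler numbers or about the transformation law exchanging $SU(2)$ and $SO(3)$.

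The proof uses no gluing maps near the lower strata. In Section 3 we obtain conical neighbourhoods from flows of vector fields, as in Thom's isotopy lemma. In Section 4 we show that on a fixed manifold the signature is a linear function of Donaldson numbers, for a large class of perturbed moduli problems. By Wall's theorems, homotopy equivalent manifolds have the same coefficients after adding sufficiently many copies of $S^2\times S^2$. In Section 5 we prove that the relevant numbers are polynomial in the number of copies, which lets us set this number equal to zero. Elliptic surfaces then determine the answer.

Descriptions of the lower strata by gluing go back to Taubes and are developed in \cite{FM}; see \cite{FL} for the analytic difficulties. The norm $\|\cdot\|_\sharp$ below is due to Taubes \cite{T}, and perturbations cut off by the local energy are due to Donaldson \cite{D}. The use of a path of metrics on $S^2\times S^2$, to keep the invariants of a stabilized manifold from vanishing, comes from Ruberman \cite{R}. For algebraic surfaces the intersection homology of Uhlenbeck spaces was studied by Baranovsky \cite{Ba}.

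\section{Notations and background}

All $4$-manifolds $X,Y,Z$ are closed, oriented, smooth and simply connected. Cohomology is \v Cech cohomology, with real coefficients unless indicated.

\subsection{Moduli spaces and Donaldson invariants}
For $\kappa\in-w^2/4+\Z$ let $\B_\kappa$ be the space of irreducible $L^2_2$ connections, modulo gauge, on the $SO(3)$-bundle over $Z$ with $w_2\equiv w$ and $p_1=-4\kappa$. The anti-self-dual (ASD) moduli space has dimension $d=8\kappa-6\chi$. It is divisible by $4$ exactly when $w^2\equiv\chi$ modulo $2$, which we always assume. The class $w$ and a homology orientation orient the determinant lines over all $\B_\kappa$, compatibly with excision and with the addition of instantons \cite[\S7.1]{DK}. Changing these choices multiplies signatures and Donaldson invariants by the same sign.

Let $\mathbb A(Z)=\Sym(H^2(Z)\oplus H^4(Z))$, graded by cohomological degree. Let $p\in H^4(Z)$ be the positive generator, and put $\Omega=\sum e_ae^a\in\Sym^2H^2(Z)$ for dual bases $e_a,e^a$. Slant product with $-p_1/4$ of the universal bundle gives an isomorphism $\mu:\mathbb A(Z)\to H^*(\B_\kappa)$ \cite[\S5.1]{DK}. The Donaldson invariants form a linear map $D^w_X:\mathbb A(X)\to\R$.

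We say that $X$ has simple type if $D^w_X(p^2z)=4D^w_X(z)$ for all $z$. By Kronheimer and Mrowka \cite{KM}, the Donaldson series is then
\[
\DD^w_X(\alpha):=D^w_X\big((1+p/2)e^\alpha\big)=e^{\alpha^2/2}\sum_ia_ie^{K_i\alpha},
\]
with finitely many basic classes $K_i$. If $\Delta$ is the Laplacian of the intersection form, it follows that
\begin{equation}\label{moments}
D^w_X(p^a\Omega^b)=2^a(\Delta^b\DD^w_X)(0)\qquad\text{for }4(a+b)\equiv d\bmod 8.
\end{equation}
Let $E$ be the exceptional class of $X\#\CP$. The blowup formula \cite{FS1} says that $D^w_{X\#\CP}(zE^k)=D^w_X(zB_k(p))$ for universal $B_k\in\Q[p]$. Blowing up preserves simple type, and it multiplies $\sum a_ie^{K_i}$ by $\cosh E$.

\subsection{Witt spaces}
By a stratified space we mean one in which each point has a neighbourhood $\R^s\times\operatorname{cone}(\Lambda)$, with $\Lambda$ a compact stratified space of smaller depth. Suppose that the top stratum is oriented and that all strata have even codimension. Then the closure of the top stratum is a Witt space. If it is compact, its middle intersection homology has a signature, which is invariant under bordisms of such spaces \cite{GM}, \cite{Si}, \cite[Ch.~9]{Fr}. We denote it by $\sign$.

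\subsection{Stable diffeomorphisms}\label{wall}
We use three theorems of Wall \cite{Wa}. Two $4$-manifolds with isomorphic intersection forms become diffeomorphic after adding sufficiently many copies of $S^2\times S^2$. If $Z$ is indefinite, every isometry of $H^2(Z\#(S^2\times S^2),\Z)$ is induced by a diffeomorphism. If a unimodular lattice has $b_\pm\ge2$, its isometries act transitively on the primitive non-characteristic vectors of a given square.

\subsection{Modular forms}
We write $q=e^{2\pi i\tau}$, $\varphi(x)=\prod_{n>0}(1-x^n)$ and $\eta(\tau)=q^{1/24}\varphi(q)$. For the Hilbert schemes of points on a simply connected algebraic surface $S$ we have \cite[\S2.5]{Go}
\begin{equation}\label{hilb}
\sum_{t\ge0}(-1)^t\sign(S^{[t]})\,x^t=\varphi(x)^{\sigma(S)}\varphi(x^2)^{-2\chi(S)}.
\end{equation}

\section{Local structure of the compactification}

\subsection{Perturbed equations}
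Fix $(Z,w,\kappa)$ and a smooth family of metrics $g_\lambda$, $\lambda\in\R^m$. We consider triples $z=(A,x,\lambda)$ with $A\in\B_{\kappa-k}$ and $x\in\Sym^kZ$. We call $k$ the \emph{level} of $z$, and the points of $x$ its \emph{bubbles}. The charge and the energy of $z$ are the measures
\[
c_z=(|F_A^-|^2-|F_A^+|^2)\,d\mathrm{vol}+\delta_x,\qquad \epsilon_z=|F_A|^2\,d\mathrm{vol}+\delta_x,
\]
normalized so that $c_z$ has total mass $\kappa$. Their values on smooth functions are called \emph{moments}. A sequence converges to $z$ if the parameters and all moments converge, and the connections converge modulo gauge in $L^2_2$ on compact subsets of $Z\setminus x$. A function is \emph{admissible} if near each $z$ it is a smooth function of $\lambda$, of finitely many moments, and of $A|_K$ for a compact domain $K\subset Z\setminus x$.

An \emph{elementary function} is an admissible function of the form
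\[
\beta(\epsilon_z(f_0))\,\Phi\big(A|_K,c_z(f_1),\dots,c_z(f_l),\lambda\big),
\]
defined to be zero if $x$ meets $K$. Here $f_0\ge0$ equals $1$ near $\partial K$, and $\beta$ is a cutoff function vanishing on $[\frac12,\infty)$. The function $\Phi$ is smooth and gauge invariant, bounded for bounded $\lambda$, and supported in a small $L^2_2$-ball about one gauge orbit over $K$. If this ball consists of irreducible connections and $\lambda$ is bounded on the support, we call the function \emph{localizing}. An \emph{elementary perturbation} is defined in the same way, with $\Phi$ equivariant and taking values in the $L^2_2$ adjoint-valued $2$-forms supported in $K$. We say that such an object \emph{avoids} a closed set $P\subset Z$ if $K\cap P=\emptyset$ and, near $P$, the function $f_0$ vanishes and $f_1,\dots,f_l$ are locally constant.

\begin{defn}
A \emph{system} $T$ consists of a family $g_\lambda$ and a finite sum $\nu$ of elementary perturbations. Let $\Sol(T)$ be the space of $z$ with $(F_A-\nu(z))^+=0$. A solution is \emph{regular} if the linearization in $(A,\lambda)$, with $x$ fixed, is onto $L^2_1$. Let $M_T$ be the set of regular solutions.
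\end{defn}

Any sequence of solutions with bounded $\lambda$ has a subsequence converging to a possibly reducible solution. Indeed, $\nu$ is bounded in $L^2_2$, so Uhlenbeck's theorem applies. Along a subsequence each term of $\nu$ either vanishes identically or allows no concentration of curvature on its domain $K$. So the connections are ASD near the limiting bubbles, and elsewhere they converge by elliptic regularity. In particular a localizing function has compact support in $\Sol(T)$, and $\Sol(T)$ is locally compact.

For any finite set $P$, the localizing functions avoiding $P$ separate the points of $\Sol(T)$ and have no common zero. Forms vanishing near a finite set are dense in $L^2_1$. Hence any compact set of solutions becomes regular if we replace $\nu$ by $\nu+\sum\zeta_i\nu_i$, with new parameters $\zeta_i$ and suitable elementary $\nu_i$ avoiding $P$.

We stratify $M_T$ by the multiplicities of the bubbles. The strata are smooth manifolds, and the top one is oriented, of dimension $n_T=8\kappa-6\chi+m$. A stratum of level $k$ with $l$ distinct bubbles has codimension $8k-4l$.

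\subsection{Conical neighbourhoods}
For a $1$-form $a$ put $\|a\|_*=\sup r^{-1}\|a\|_{L^2(B_r)}$, the supremum being over all balls. We will consider variations of $z$ in which the bubbles move along a vector field $v$, supported where $A$ is ASD, and $A$ changes by $a-\iota_vF_A$. The derivative of the charge is then
\begin{equation}\label{dc}
\dot c_z(f)=c_z(vf)+\mathrm{const}\int_Z df\wedge\operatorname{tr}(a\wedge F_A).
\end{equation}

\begin{defn}
A \emph{tame field} on an open subset of $M_T$ consists of a smooth vector field on each stratum, with two properties. It differentiates admissible functions to continuous functions. Locally it is a variation as above, with $\|v\|_{C^1}$ and $\|a\|_*$ bounded. A continuous function is \emph{good} if it is smooth on the strata and its derivative along every locally defined tame field is continuous.
\end{defn}

\begin{thm}\label{cone}
The set $M_T$ is open in $\Sol(T)$. Let $\psi:M_T\to\R^c$ be good, and a submersion on the stratum $\Sigma$ through $z$. Then $z$ has a stratified neighbourhood $\R^{\dim\Sigma}\times\operatorname{cone}(\Lambda)$ on which $\psi$ is a coordinate projection.
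\end{thm}

Fix a regular solution $z$ with bubbles $\sum k_ix_i$. Choose small disjoint balls $B_i$ about the $x_i$ on which $\nu$ vanishes near $z$. Solutions close to $z$ are ASD on the $B_i$ and have all their bubbles in $\bigcup\frac12B_i$. Let $v_\delta$ be the sum of the Euler vector fields of coordinates centred at the $x_i$, cut off between the radii $\delta$ and $2\delta$.

\begin{lem}\label{fields}
Near $z$ all solutions are regular, and there are tame fields whose values span $T_z\Sigma$. For small $\delta$ there is a tame field $V_\delta$, on a neighbourhood of $z$ depending on $\delta$, with $v=v_\delta$ and $\|a\|_*\le C\delta$. Moreover $V_\delta(z)\to0$ as $\delta\to0$.
\end{lem}

\begin{proof}
Put $\|h\|_\sharp=\sup_y\int|h|\operatorname{dist}(y,\cdot)^{-2}$. This norm is dominated by the $L^4$ norm. We claim that $\|F_A\|_\sharp$ is bounded near $z$. A dyadic annulus about $y$ in $B_i$ contributes at most a constant times the square root of its energy. Apart from boundedly many annuli, these annuli form boundedly many chains of small total energy. Along such a chain the energy decays exponentially from both ends (\cite[Prop.~7.3.3]{DK}; for general metrics see \cite{GP}, \cite[Thm.~2.1]{WY}). The claim follows.

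Let $G_A=(\nabla_A^*\nabla_A+1)^{-1}$ on self-dual forms. By the Weitzenb\"ock formula, a constant multiple $P_A$ of $d_A^*G_A$ satisfies
\[
d_A^+P_Ah=h+\mathcal R\,G_Ah,
\]
where $\mathcal R$ is algebraic in the Riemannian curvature and in $F_A^+=\nu^+$. Kato's inequality bounds $|G_Ah|$ by the scalar Green operator applied to $|h|$. Thus $\|G_Ah\|_\infty\le C\|h\|_\sharp$, and $\|G_Ah\|_{L^s}\le C_s\|h\|_{L^2}$ for $s<\infty$. Integration by parts gives
\[
\int_{B_r}|\nabla_AG_Ah|^2\le C\int_{B_{2r}}\big(r^{-2}|G_Ah|^2+|h||G_Ah|\big)\le Cr^2\|h\|_\sharp^2,
\]
and so
\begin{equation}\label{morrey}
\|P_Ah\|_*\le C\|h\|_\sharp .
\end{equation}

Let $\HH$ be the Hilbert space of self-dual forms which are $L^2$ on $Z$ and $L^2_1$ outside $\bigcup\frac12B_i$. Let $\LL$ be the linearization of the equation. Then $\LL P_A=1+Q$, where $Q$ is compact on $\HH$ and uniformly bounded from $\HH$ to $L^4$.

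We show that $Q$ is continuous in norm, also across strata. Let $z_n\to z'$, with $z'$ near $z$. Identify the bundles by isometries which realize the convergence on an exhaustion of the complement of the bubbles, and which are merely measurable elsewhere. Let $h_n\to h$ weakly in $\HH$. The sections $u_n=G_{A_n}h_n$ are bounded in every $L^s$, and $\nabla u_n$ is bounded in $L^2$. Away from the bubbles they subconverge weakly in $L^2_2$, and weakly in $L^2_3$ on the domains of $\nu$. Points have zero capacity, so the limit is $G_{A'}h$. Hence $u_n$ converges strongly in every $L^s$. The identity $\|\nabla u_n\|^2+\|u_n\|^2=\langle h_n,u_n\rangle$ shows that $\nabla u_n$ converges strongly in $L^2$. By \eqref{dc}, the derivatives of the moments along $P_{A_n}h_n$ converge. As $\nu$ takes values in $L^2_2$, we conclude that $Q_nh_n\to Qh$ strongly. This implies convergence in norm.

Now take triples $(b,\dot\lambda,v)$, where $v$ is supported in the $B_i$ and the $1$-form $b$ vanishes there. We transport $b$ to nearby solutions by a gauge slice. The term
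\[
h_0=-d_A^+(\iota_vF_A)+(\partial_{\dot\lambda}\pi^+)F_A
\]
is algebraic in $F_A$; here $\pi^+$ is the self-dual projection. Its first summand is bounded by $|F_A|$ times the trace-free part of the Lie derivative of the metric along $v$. Thus $h_0$ is weakly continuous in $\HH$ and bounded in $\|\cdot\|_\sharp$. Let $W$ be the variation with data $\dot\lambda$, $v$ and $a=b-P_Ah_0$. By the previous paragraph, $\LL W$ is continuous in $\HH$ and bounded in $L^4$.

The image of $P_A$ has finite codimension modulo gauge. After shrinking the $B_i$, we can therefore choose finitely many $W_j$ which together with it span all variations of $z$ along its stratum. The operators
\[
\HH\oplus\R^l\to\HH,\qquad (h,t)\mapsto\LL\big(P_Ah+\textstyle\sum t_jW_j\big)
\]
are continuous in norm and smooth along the strata. They are onto at $z$, already when restricted to variations with $v=0$. So they are onto nearby, which gives regularity. They have continuous right inverses with $v=0$, and their kernels form a vector bundle which maps onto $T_z\Sigma$. An element of the kernel satisfies $h=-Qh-\sum t_j\LL W_j$, so $h$ is bounded in $L^4$. By \eqref{morrey} and the convergence just proved, continuous sections of the kernel which are smooth on the strata give tame fields.

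Finally take the triple $(0,0,v_\delta)$. Then $|h_0|\le C\delta|F_A|$ within radius $\delta$. Between the radii $\delta$ and $2\delta$ the curvature is bounded for solutions close to $z$. So $h_0$ is $O(\delta)$ in $L^2$ and in $\|\cdot\|_\sharp$, and $\LL W$ is $O(\delta)$ in $\HH$ and in $L^4$. Correcting $W$ by the right inverse gives $V_\delta$.
\end{proof}

\begin{lem}\label{scale}
Near $z$ there is a good function $\rho\ge0$ with zero set $\Sigma$, such that $|V\rho|\le C_V\rho$ for every tame field $V$. Moreover $|V_\delta\rho-\rho|\le C\delta\rho$ sufficiently close to $z$.
\end{lem}

\begin{proof}
Let $c_i$ be the charge multiplied by a cutoff function about $x_i$. We choose the cutoff so that, near $z$, this positive measure has mass less than $k_i+\frac12$. Let $\theta$ be a decreasing function, equal to $1$ near $0$ and supported in $[0,1]$. Let $\xi$ be a decreasing function, equal to $1$ on $(-\infty,-\frac23]$, with zero set $[-\frac13,\infty)$. For a small fixed $r_0$ put
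\[
E_i(r)=\iint\theta\big(|y-y'|/r\big)\,dc_i\,dc_i,\qquad
\rho_i=\int_0^{r_0}\xi\big(E_i(r)-k_i^2\big)\,dr,\qquad\rho=\sum\rho_i .
\]
The function $E_i$ is increasing, and $E_i(0+)$ is the sum of the squares of the multiplicities of the bubbles. So $\rho$ is continuous, smooth on the strata, and vanishes exactly on $\Sigma$.

We claim that near $z$ the function $\xi'(E_i(r)-k_i^2)$ is supported in $r\le C\rho_i$. If $E_i(r)=k_i^2-\frac23$, then $r\le\rho_i$. So if the claim fails, there are $z_n\to z$ and $r_n\to0$ with $E_i(r_n)=k_i^2-\frac23$ and $E_i(nr_n)\le k_i^2-\frac13$. Some ball of radius $r_n$ has mass at least $(k_i^2-\frac23)/(k_i+\frac12)>k_i-1$. Rescale about this ball and pass to a limit. We get an ideal instanton on $\R^4$. Its charge is an integer, hence at least $k_i$. This gives $\liminf E_i(nr_n)\ge k_i^2$, a contradiction.

We compute $VE_i(r)$ from \eqref{dc}. The term containing $v$ is bounded because $v$ is Lipschitz. For the other term, cover by balls $B$ of radius $r$ with bounded overlaps, and let $m_B$ be the energy in $3B$. The term is at most
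\[
C\sum_B r^{-1}m_B\,\|a\|_{L^2(B)}\,m_B^{1/2}\le C\|a\|_* .
\]
With the claim, this gives $|V\rho_i|\le C_V\rho_i$. Where $\rho_i>0$, only radii bounded away from $0$ contribute to $V\rho_i$. So $V\rho$ is continuous.

For $v=v_\delta$ the first term is $-rE_i'(r)$, up to the contribution of pairs of points outside radius $\delta/2$. There the curvature is bounded, so this contribution is $O(r^4)$. Integration by parts in $r$ gives $V_\delta\rho_i=\rho_i+O((\delta+\rho_i^4)\rho_i)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cone}]
First we show that a tame field $V$ has a continuous local flow preserving the strata. Admissible functions are Lipschitz along its trajectories. So trajectories stay in a compact set for a uniform time, and they are equicontinuous. By Lemma \ref{scale} and Gronwall's inequality, a trajectory cannot reach another stratum in finite time. For the same reason, a limit of trajectories which meets a stratum stays in it. Such a limit is a trajectory, because admissible functions give coordinates on the stratum and have continuous derivatives along $V$. Uniqueness of trajectories on each stratum now gives continuity.

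Complete $\psi$ by admissible functions to a map $\pi$ which gives coordinates on $\Sigma$; we may assume $\pi(z)=0$. By Lemma \ref{fields} there are tame fields $V_j$ with $V_j\pi_i=\delta_{ij}$. Their flows identify a neighbourhood of $z$ with the product of a cube and a neighbourhood of $z$ in $\pi^{-1}(0)$.

Put $V=V_\delta-\sum(V_\delta\pi_j)V_j$. Then $V\pi=0$. For small $\delta$ the two lemmas give $V\rho\ge\rho/2$ near $z$. The only zero of $\rho$ on $\pi^{-1}(0)$ is $z$. So for small $\varepsilon$ the flow of $V$ identifies $\{\pi=0,\rho\le\varepsilon\}$ with the cone on the compact set $\Lambda=\{\pi=0,\rho=\varepsilon\}$. The good map $(\pi,\rho)$ is a submersion on the strata along $\Lambda$. By induction on the codimension of $\Sigma$, the set $\Lambda$ is a stratified space.
\end{proof}

Tame fields can be patched by admissible partitions of unity. So a proper good map is trivial near any value which is regular on all strata, and its fibre has a signature.

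\begin{cor}\label{inv}
For $X$ and $w$ as in the introduction, $\M^w_\kappa(X)$ is a compact oriented Witt space, and its signature does not depend on the generic metric.
\end{cor}

\begin{proof}
There are no flat connections. Along a generic path of metrics there are no reducible solutions, and the parametrized moduli spaces are regular \cite[\S4.3]{DK}. Apply Theorem \ref{cone} with $\nu=0$ and $\psi=\lambda$.
\end{proof}

The same argument applies to any metric for which all solutions are irreducible and regular.

\section{Signatures and Donaldson numbers of cycles}

\subsection{Cycles}
A \emph{$d$-cycle} on $(Z,w,\kappa)$ is a system $T$ with a class $u\in H^{n_T-d}_c(\Sol(T))$. From now on $d$ is divisible by $4$. The basic example is the unperturbed equation for a generic metric, with $u=1$.

A system $T'$ is an \emph{enlargement} of $T$ if $T$ is obtained from it by fixing the values of some parameters $\zeta$. By continuity of \v Cech cohomology, $u$ extends to nearby values of $\zeta$. Multiplying by a Thom class in $\zeta$ with small support gives a $d$-cycle for $T'$, which we identify with $u$. Thus we can always assume that $u\in H_c^*(M_T)$.

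Any two systems have a common enlargement: use one more parameter to turn off the first perturbation, then change the metrics, then turn on the second perturbation. So cycles can be added.

We define the signature $L(u)$ by Thom's construction of $L$-classes. Let $u\in H_c^*(M_T,\Q)$. By Serre's finiteness theorem, for large $a$ a multiple $bu$ is the pullback of the generator under a map $M_T\times\R^a\to S^{n_T-d+a}$ which is constant outside a compact set. This map is stably unique up to torsion. Approximate it by a good map, and let $L(u)$ be $1/b$ times the signature of a generic fibre. By Theorem \ref{cone}, $L(u)$ is well defined and additive. It is unchanged by enlargement, because the fibre is unchanged. We extend $L$ linearly to real classes.

\subsection{The classes $\mu$}
\begin{lem}\label{mu}
To $\omega\in H^i(Z)$, $i=2,4$, one can associate a class $\mu(\omega)$ of degree $i$ on the space of all $z$, with the following properties.
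\begin{enumerate}
\item Where no bubble lies in the support of a form representing $\omega$, it is the usual slant product.
\item Adding bubbles at $y_1,\dots,y_k$ adds $\sum y_j^*\omega$ to it.
\item On $\M^w_\kappa(X)$ the products of these classes give the Donaldson invariants.
\end{enumerate}
\end{lem}

\begin{proof}
Admissible functions factor locally through manifolds $\B(K)\times\R^l$, where $\B(K)$ is the space of irreducible connections over $K$. Let $\mathcal F^\bullet$ be the sheaf of germs of differential forms on these manifolds, in the limit over $K$ and the moments. It is a resolution of $\R$. Using a partition of unity, extend the tautological connection to a connection on the universal bundle away from the bubbles. Let $c$ be its Chern--Weil form for $-p_1/4$.

Let $\mathcal E^\bullet$ be the following subcomplex of the constant sheaf with stalk the de Rham complex of $Z$. It consists of the functions that are locally constant near the bubbles, and the forms of positive degree that vanish near them. By the Poincar\'e lemma the inclusion is a quasi-isomorphism. Send a form $\omega$ of positive degree to $\int_Zc\wedge\omega$, and a function $f$ to $c_z(f)$. The charge in a ball is a locally constant integer plus a Chern--Simons invariant of the boundary. So $c_z(f)$ is locally a function on $\B(K)$, with differential $\pm\int_Zc\wedge df$. With the usual signs we get a chain map $\mathcal E^\bullet\to\mathcal F^\bullet$. It induces $\mu$ on hypercohomology, and (1) and (2) follow from the construction.

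By (1), the class $\mu(\omega)$ is supported on the union of the usual geometric representative and the locus where a bubble lies in the support of $\omega$. Off this locus it is dual to the representative. By the counting argument defining the Donaldson invariants (\cite[\S9.2]{DK}, \cite[\S2]{KM}), these supports intersect only in the top stratum. This gives (3).
\end{proof}

Let $M_T^{(k)}$ be the space of $(z,y_1,\dots,y_k)\in M_T\times Z^k$ with $y_1+\dots+y_k\le x$. Its part of level $k$ is an oriented manifold of dimension $n_T-4k$, and the rest has codimension at least $4$. So it has a fundamental class in Borel--Moore homology. Put
\[
\mathbb I_d(Z)=\bigoplus_{k\ge0}\big(\mathbb A(Z)\otimes H^*(Z^k)^{S_k}\big)_{d-4k}.
\]
For $I=\alpha\otimes\gamma$ in the $k$-th summand, we define the \emph{Donaldson number} of a $d$-cycle as
\[
D_I(u)=\big\langle u\,\mu(\alpha)\,\gamma,[M^{(k)}_T]\big\rangle .
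\]
It is unchanged by enlargement.

\subsection{The linear relation}
\begin{prop}\label{linear}
\begin{enumerate}
\item Every linear form on $\mathbb I_d(Z)$ equals $I\mapsto D_I(u)$ for some $d$-cycle $u$. One can choose its system to have a fixed metric and to avoid a ball.
\item There is a unique $\ell=\ell(Z,w,\kappa)\in\mathbb I_d(Z)$ with $L(u)=D_\ell(u)$ for all $d$-cycles $u$.
\end{enumerate}
\end{prop}

Let $M_{T,k}$ be the part of $M_T$ of level $k$. It is an oriented orbifold, so
\[
H_c^{n_T-j}(M_{T,k})=H_{j-4k}(M_{T,k}).
\]
Under this duality, enlargement corresponds to the map induced by inclusion.

\begin{lem}\label{exhaust}
Every class in $H_*(\B_{\kappa-k}\times\Sym^kZ)$ comes from $M_{T',k}$ for some enlargement $T'$ of $T$. A class in $H_*(M_{T,k})$ which maps to zero there vanishes in some enlargement. The new perturbations can be chosen to avoid a point avoided by $T$, and no new metrics are needed.
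\end{lem}

\begin{proof}
We may order the bubbles. Rational homology is rational framed bordism. So it suffices to consider a family $(A_s,x_s,\lambda_s)$, parametrized by a compact manifold, whose boundary lies in $M_{T,k}$. We must deform it into some $M_{T',k}$, keeping the homology class of the boundary. We take the family constant along a collar.

Call a self-dual form allowed for $s$ if it is $L^2_2$ and vanishes near $x_s$ and near the given point. Allowed forms are dense in $L^2_1$. Choose finitely many smooth families of allowed forms which span the cokernels of the $d^+_{A_s}$. Then approximate $F^+_{A_s}$ closely by a smooth family of allowed forms, with equality near the boundary. The implicit function theorem gives a small deformation of $A_s$, trivial near the boundary, after which $F^+_{A_s}$ is allowed.

Embed the parameter manifold in a Euclidean space. Gauge slices and a partition of unity in $s$ give a finite sum $\nu'(z,s)$ of elementary perturbations which equals $(F_{A_s}-\nu)^+$ at $(A_s,x_s,\lambda_s,s)$. The perturbation $\nu+t\nu'$, with the new parameters $s$ and $t$, is an enlargement, and the family solves it at $t=1$. On the boundary $\nu'$ vanishes, so there we can move first $t$ and then $s$ to $0$ through solutions. A further enlargement makes all these solutions regular.
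\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]
We use the exact sequences in compactly supported cohomology for the open sets $M_{T,\le k}$ of level at most $k$. They are compatible with enlargement. Suppose that $u$ comes from $M_{T,\le k}$. Then its Donaldson numbers of level greater than $k$ vanish. By Lemma \ref{mu}, those of level $k$ are equivalent to the image of $u|_{M_{T,k}}$ in $H_{d-4k}(\B_{\kappa-k}\times\Sym^kZ)$.

(1) Any class in this group comes from some $M_{T,k}$, by Lemma \ref{exhaust}. The successive obstructions to extending it over $M_{T,\le k}$ lie in $H_{d-4i-1}(M_{T,i})$ for $i<k$. The spaces $\B_{\kappa-i}\times\Sym^iZ$ have no odd homology, so each obstruction vanishes after an enlargement. Descending induction on $k$ proves (1). Finitely many perturbations avoiding a point also avoid a ball.

(2) Suppose that all $D_I(u)$ vanish, and that $u$ comes from $M_{T,\le k}$. By Lemma \ref{exhaust}, the restriction of $u$ to level $k$ vanishes after an enlargement. Then $u$ comes from level at most $k-1$. By induction $u$ vanishes in some enlargement, so $L(u)=0$. Hence $L$ is a linear combination of the $D_I$. Uniqueness follows from (1).
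\end{proof}

The orthogonal group of $H^2(Z)$ acts on $\mathbb I_d(Z)$. By classical invariant theory, the invariants are spanned by the symmetrized monomials in
\[
p,\qquad\Omega,\qquad y_i^*p,\qquad\textstyle\sum_a e_a\otimes y_i^*e^a,\qquad\sum_a y_i^*e_a\,y_j^*e^a\quad(i\ne j),
\]
in which each $y_i$ occurs at most once. We call these the \emph{invariant monomials}. They are indexed by a finite set independent of $Z$, and they are linearly independent if $b_2(Z)>d$.

\section{Connected sums and blowups}

We will add to $X$ copies of one of two manifolds $Y$. Each comes with a class $w_Y$, a least charge $\kappa_Y$, and a space $R$ of framed solutions of that charge.

(a) $Y=\CP$, with any metric and $w_Y=0$. Here $\kappa_Y=0$. The only solution of this charge is the trivial connection, which is unobstructed, and $R$ is a point.

(b) $Y=S^2\times S^2$, with $w_Y=(1,1)$ and the product metrics whose ratio of areas is $e^\upsilon$. We treat $\upsilon$ as a parameter. Here $\kappa_Y=\frac12$. Irreducible solutions correspond to stable bundles, which are unobstructed, and at charge $\frac12$ their moduli space has negative dimension. So the only solution of this charge is the reducible connection given by $\mathcal O(1,-1)$ at $\upsilon=0$. The bundles $\mathcal O(1,-1)^{\pm1}$ have no cohomology, and the wall is crossed transversally. So this solution is unobstructed in the family, and $R=SO(3)/S^1=S^2$. For bounded charge there are no solutions when $|\upsilon|$ is large, because $w_Y$ has odd degree on both rulings \cite[\S5.3]{HL}.

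For $S\subset\{1,\dots,N\}$ let $Z_S$ be the connected sum of $X$ with copies $Y_j$, $j\in S$. We give it the class $w+\sum w_{Y_j}$ and the charge $\kappa+|S|\kappa_Y$. A function of $S$ has \emph{degree at most $D$} if it is a polynomial of degree at most $D$ in the indicator variables of $S$. Its average over the sets with $|S|=j$ is then a polynomial in $j$ of degree at most $D$, for $0\le j\le N$.

\begin{thm}\label{poly}
Let $(T,u)$ be a $d$-cycle on $X$, with a fixed metric and avoiding a ball $B$. There is a number $D$ with the following property. For every $N$ there are $d$-cycles $u_S$ on the $Z_S$, with $u_\emptyset=u$, such that $L(u_S)$ has degree at most $D$, and so has $D_I(u_S)$ for every invariant monomial $I$.

Furthermore, $\sign\M^w_\kappa(X\#m\CP)$ is a polynomial in $m\ge0$ of degree at most $2d$.
\end{thm}

\subsection{Decoupling a neck}
Let $H=[0,5]\times S^3$, with coordinate $t$. We regard it as the outer part of a ball $D_+$ centred at $t=+\infty$, and also of a ball $D_-$ centred at $t=-\infty$. Give both balls nearly flat metrics. Give $H$ a nearly cylindrical conformal structure, equal to that of $D_+$ for $t\le2$ and to that of $D_-$ for $t\ge3$.

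Let $\beta_+$ be a cutoff function equal to $1$ for $t\le1$ and to $0$ for $t\ge2$, and put $\beta_-(t)=\beta_+(5-t)$. Let $a_\pm$ be small ASD connections on $D_\pm$ in Coulomb gauge. We call $\beta_+a_++\beta_-a_-$ their \emph{splice}.

\begin{lem}\label{neck}
On a neighbourhood $\mathcal V$ of the trivial orbit over $H$ there is a smooth equivariant map $\nu_H$ to $L^2_2$ forms supported in $1\le t\le4$, with the following properties.
\begin{enumerate}
\item We have $F_A^+=\nu_H(A)$ if and only if $A$ is gauge equivalent to a splice. The pair $(a_+,a_-)$ depends smoothly on $A$, and is unique up to a common constant gauge transformation.
\item Let $s\in[0,1]$. A solution of finite energy of $F_A^+=s\nu_H(A)$ on the standard cylinder $\R\times S^3$, with $A|_H\in\mathcal V$, is flat or has charge at least $1$.
\end{enumerate}
\end{lem}

\begin{proof}
Modulo gauge, the solutions of $d^+a=0$ on the cylinder are sums of modes $e^{-\alpha t}\phi$. Here $\phi$ is a coclosed eigenform on $S^3$, and $\alpha\ne0$. Let $\Pi(a)$ consist of the components with $\alpha>0$ at $t=0$ and those with $\alpha<0$ at $t=5$. Separation of variables shows that $(d^+,\Pi)$ is an isomorphism on the $L^2_2$ Coulomb slice of $H$. Hence $(F^+,\Pi)$ is a local diffeomorphism on this slice, also for nearby metrics.

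The linearized solutions on $D_\pm$ are the sums of modes with $\pm\alpha>0$. So $\Pi$ of the splice, put into Coulomb gauge, is a local diffeomorphism on the manifold of pairs $(a_+,a_-)$. For $A$ in the slice, let $\nu_H(A)$ be $F^+$ of the unique splice with the same value of $\Pi$. This proves (1).

In (2) the connection extends to $S^4$, and its energy is its charge plus $2\|s\nu_H\|^2$. Take $\mathcal V$ small. If the charge is not positive, then it is zero, and $A$ is $L^2_2$-close to the trivial connection. A solution of the linearized equation extends over both poles, so $\Pi(a)=0$. The linearization of $\nu_H$ then vanishes on it, so $d^+a=0$ and $a$ is exact. Thus the trivial solution is isolated, uniformly in $s$.
\end{proof}

\subsection{Construction of the cycles}
Choose distinct points $x_1,\dots,x_N$ in the interior of $B$, and let $P$ be the set of these points. Let $D_j$ be the closed ball of radius $r$ about $x_j$. For $j\in S$ we attach $Y_j$ along a neck $H_j$ as above. We take $D_+=D_j$, and for $D_-$ a ball of radius $r$ in $Y$. The radius $r$ will be chosen last.

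An elementary function or perturbation on $X$ which avoids $P$ makes sense on $Z_S$ for small $r$. We extend the test functions $f_i$ by constants over the $Y_j$, and subtract $\kappa_Y\sum_{j\in S}f_i(x_j)$ from the charge moments. Let $T_S$ be the system obtained in this way from $T$, with a term added on each neck. This term is $\nu_{H_j}$ times an elementary function with values in $[0,1]$, supported in $\mathcal V$ and equal to $1$ near the trivial connection. In case (b), $T_S$ also has the parameters $\upsilon_j$, $j\in S$, in a bounded open interval.

We call a solution \emph{standard at $j$} if this last function equals $1$ near it, and the connection on $Y_j$ obtained by filling in $a_-$ has charge $\kappa_Y$ and no bubbles. Filling in $a_+$ on the other side then gives a solution of $T_{S\setminus j}$. It has the same values on all elementary functions avoiding $D_j$.

\begin{lem}\label{limit}
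Let $r\to0$, and let $z_r$ be solutions of $T_S$ with bounded parameters. A subsequence converges over $X\setminus P$ to a possibly reducible solution $z$ of $T$, in such a way that the elementary functions avoiding $P$ converge to their values at $z$. Let $k_j\ge0$ be the multiplicity of $x_j$ as a bubble of $z$. For $j\in S$ the limit on $Y_j$ has charge at most $\kappa_Y+k_j$. If $k_j=0$, then $z_r$ is standard at $j$ for small $r$.
\end{lem}

\begin{proof}
The energy is bounded, so we have limits on $X$, on the $Y_j$, and on the cylinders centred at the $H_j$. The charge concentrating at $x_j$, for $j\in S$, is a sum of three terms. The first is the charge on $Y_j$, which is at least $\kappa_Y$. The second is the charge on the cylinder, which is nonnegative by Lemma \ref{neck}(2). The third is the charge lost in bubbles and along the tubes, where the connections are ASD, and it is nonnegative too. We define $k_j$ as this sum minus $\kappa_Y$. It is an integer, and the shifted moments converge. If $k_j=0$, the first term is $\kappa_Y$ and the others vanish. By Lemma \ref{neck}(2), the connections then tend to the trivial one near $H_j$.
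\end{proof}

The localizing functions avoiding $P$ embed the one-point compactification of $\Sol(T)$ into a product of lines. So finitely many of them give a map $\Theta:\Sol(T)\to\R^l$ with $u=\Theta^*u_0$. Here $u_0$ is a class on a neighbourhood $U$ of the image and of $0$, relative to a ball $\{|y|<\delta\}$. We can take the functions with supports in a fixed compact neighbourhood $C$ of the support of $u$, independent of $N$. Let $k_C$ be the maximal level on $C$, and put $D_0=\dim C+k_C$. In case (b) we choose the interval for $\upsilon$ so that near its ends there are no solutions on $Y$ of charge at most $\kappa_Y+k_C$.

By Lemma \ref{limit}, for small $r$ the map $\Theta$ sends $\Sol(T_S)$ into $U$, and $\{|\Theta|\ge\delta/2\}$ is compact. We put
\[
u_S=\Theta^*u_0\cdot\prod_{j\in S}\mu_j .
\]
In case (a) we take $\mu_j=1$. In case (b) we take $\mu_j=\mu(\omega_j)$, with $\omega_j\in H^2(Y_j)$ chosen so that $\mu_j$ has integral $1$ over $R$. This is possible because the universal bundle on $R\times Y$ has $p_1=(c_1(\mathcal O(1,-1))\pm c_1(TR))^2$. As $n_{T_S}=n_T+|S|\dim R$, the class $u_S$ is a $d$-cycle.

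\begin{lem}\label{cover}
There are smooth functions $o_1,\dots,o_N$ of finitely many elementary functions avoiding $P$, such that for small $r$ the following holds on $\{|\Theta|\ge\delta/2\}$.
\begin{enumerate}
\item At each point, $o_j<0$ for all but at most $D_0$ indices $j$.
\item For $j\notin S$, splicing identifies $\Sol(T_{S\cup j})$ with $\Sol(T_S)\times R$ over $\{o_j<1\}$. These identifications commute for different $j$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $C_j\subset C$ be the closed set where $x_j$ is a bubble. Choose open neighbourhoods $U_j$ of the $C_j$, no $k_C+1$ of which meet. Choose an open cover of $C$ whose members have the following property for every $j$. Either the member lies in $U_j$, or on it $A|_K$ lies in a small slice about an irreducible connection, for a domain $K$ without bubbles which contains $x_j$ in its interior and no other $x_i$.

By Ostrand's theorem \cite{O} there are $N$ families of disjoint open sets refining this cover, such that any $\dim C+1$ of the families cover $C$. Let $O_j$ be the union of those sets of the $j$-th family which do not lie in $U_j$. Each point lies in all but at most $D_0$ of the $O_j$. By the Stone--Weierstrass theorem we can choose $o_j$ satisfying (1) on $C$, with $o_j>1$ on $C\setminus O_j$.

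Now apply Lemma \ref{limit}. For small $r$ it gives (1). It also shows that the solutions of $T_{S\cup j}$ with $o_j\le1$ are standard at $j$. Likewise the solutions of $T_S$ with $o_j\le1$ are nearly trivial on $D_j$, and each is close to just one of the pieces of $O_j$. The slice belonging to this piece gives a frame at $x_j$. By Lemma \ref{neck}(1), the standard solutions over a given solution of $T_S$ are parametrized by the gluing data, which this frame identifies with $R$. The operations for different $j$ take place in disjoint regions and do not change each other's frames. So they commute.
\end{proof}

\subsection{Proof of Theorem \ref{poly}}
Fix disjoint sets $S_0,J\subset\{1,\dots,N\}$ with $|J|>D_0$. We will show that
\begin{equation}\label{alt}
\sum_{S_0\subset S\subset S_0\cup J}(-1)^{|S|}L(u_S)=0 .
\end{equation}
To do this we put all these cycles into one space $\W$ over $\R^J$. For $s\in(\R\setminus0)^J$ let $S(s)=S_0\cup\{j:s_j>0\}$. The fibre of $\W$ over $s$ is the open part $|\Theta|>\delta/2$ of
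\[
\Sol(T_{S(s)})\times R^{\{j\,:\,s_j<0\}}.
\]
We continue $\W$ across the wall $s_j=0$ along $\{o_j<1\}$, using Lemma \ref{cover}(2). The result is a locally compact Hausdorff space. A closed subset is compact if on it $s$ is bounded, $|\Theta|\ge\delta$, and $o_j\le\frac12$ whenever $|s_j|\le\frac12$.

Next we make a given compact subset regular. Near a point where $s_j=0$ for $j\in J'$, we use only perturbations avoiding the discs $D_j$, $j\in J'$. To see that these suffice, work on the side where the discs are present. An element of the cokernel which annihilates all such perturbations is supported in the discs. It is annihilated by $d_A^*$ near them, because $T$ avoids $B$. So it vanishes by unique continuation. On the other sides the equation splits by Lemma \ref{neck}(1), and it is regular because the solution on $Y$ is unobstructed. We add finitely many such perturbations, with cutoff functions in $s$ and with small parameters $\zeta$. Being standard is an open condition, so the identifications across the walls persist near the compact set. We still write $\W$ for the regular part of the result.

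The transition maps preserve admissible functions, by Lemma \ref{neck}(1). They do nothing near the bubbles, so they preserve tame fields. They are splicing maps, so they act on orientations by the excision isomorphism, which commutes with the addition of instantons. We orient $R$ accordingly, and then all levels of $\W$ are oriented. Thus Theorem \ref{cone} holds for $\W$. The functional $L$ on $H_c^*(\W)$ and the classes $[\W^{(k)}]$ are defined as before.

For a class on $Z_{S_0}$, the construction of Lemma \ref{mu} also works on $\W$. We use only forms which vanish on $D_j$ or $Y_j$, for $j\in J$, and functions which are constant there. In the same way, for $j\in J$ the class $\mu_j$ is defined on a neighbourhood of $\{s_j\ge0\}$. Near $s_j=0$ it is the pullback of the generator of the top cohomology of $R$, by Lemma \ref{mu}(1). By the Mayer--Vietoris sequence it extends to a class $\mu_j$ on $\W$ which equals this generator on $\{s_j<0\}$.

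For $t\in[0,1]$ consider the map
\[
\Psi_t=\big((s_j^2-(1-t)-t\,o_j)_{j\in J},\ \zeta\big)
\]
from $\W$ to a Euclidean space. Let $\vartheta$ be a Thom class of this space, with support close to $0$. The classes
\[
U_t=\Psi_t^*\vartheta\cdot\Theta^*u_0\cdot\prod_{j\in S_0\cup J}\mu_j
\]
are supported in a fixed compact set, by the criterion above. So they are all equal in $H^*_c(\W)$. At each point some $o_j$ with $j\in J$ is negative, so $U_1=0$. On the other hand $U_0$ is supported near the points $s\in\{\pm1\}^J$. The contribution of such a point to $L(U_0)$ is $\prod_js_j\cdot L(u_{S(s)})$. This proves \eqref{alt}. Taking $S_0=\emptyset$, we see by M\"obius inversion that $L(u_S)$ has degree at most $D_0$.

Pairing $U_0=0$ with classes on $\W^{(k)}$ gives \eqref{alt} with $D_I$ in place of $L$, for every $I\in\mathbb I_d(Z_{S_0})$. Now expand an invariant monomial of $Z_S$ according to the decomposition $H^2(X)\oplus\bigoplus_{j\in S}H^2(Y_j)$. It becomes a sum of terms $I_{S_0}\in\mathbb I_d(Z_{S_0})$ over the subsets $S_0\subset S$ with $|S_0|\le d$, and $I_{S_0}$ does not depend on $S$. So its value on $u_S$ has degree at most $D=D_0+d$.

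For the last statement take case (a), with the unperturbed equation for a generic metric and $u=1$. Then $D_0\le d+d/8$. There are no reducible solutions on $X$. So by Lemma \ref{limit} the space $\Sol(T_S)$ is compact, and $u_S=1$. It stays compact while we scale the neck perturbations to zero and then move to a nearby generic metric. Hence $L(u_S)=\sign\M^w_\kappa(Z_S)$. \qed

\section{The universal formula}

\begin{thm}\label{univ}
There are polynomials $P_{b_+,b_-,d}\in\Q[p,\Omega]$ with the following property. Let $X$ be a closed, oriented, simply connected smooth $4$-manifold with $b_+\ge3$ odd, let $w\not\equiv0$ modulo $2$, and let $d=8\kappa-6\chi$ be divisible by $4$. Then
\[
\sign\M^w_\kappa(X)=D^w_X\big(P_{b_+,b_-,d}(p,\Omega)\big).
\]
The monomials $p^a\Omega^b$ occurring in $P_{b_+,b_-,d}$ satisfy $4(a+b)\equiv d$ modulo $8$.
\end{thm}

\begin{proof}
\emph{Case 1:} Assume that $X=X_0\#m\CP$ with $m>d$, and that $w$ comes from $X_0$. For the given $b_+,b_-,d$, fix one pair $(X',w')$ of this kind. Then $w^2\equiv w'^2$ modulo $4$. Let $Z_j$ and $Z'_j$ be obtained from $X$ and $X'$ by adding $j\ge1$ copies of $S^2\times S^2$, with classes $w_j$ and $w'_j$ as in case (b).

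The classes $w_j$ and $w_j'$ are primitive and not characteristic. Replacing one summand $(1,1)$ by $(1,1+2a)$ changes the square by $4a$, and does not change the class modulo $2$. So by \S\ref{wall}, for $j\ge j_0$ there is a diffeomorphism $Z_j\cong Z'_j$ which matches $w_j$ and $w'_j$ modulo $2$. It identifies the elements $\ell$ of Proposition \ref{linear}, since these do not depend on the common choice of orientation.

For the same reason, $\ell(Z_j)$ is invariant under all isometries of the lattice which fix $w_j$ modulo $2$. By Borel's density theorem it is invariant under the special orthogonal group. As $b_2>d$, it is a combination of invariant monomials. So there are numbers $c_I(j)$ with
\begin{equation}\label{stable}
L=\sum_Ic_I(j)D_I
\end{equation}
for all $d$-cycles on $Z_j$ and on $Z'_j$.

Let $I_1,\dots,I_n$ be the invariant monomials. They are independent on $X'$. By Proposition \ref{linear}(1) there are cycles $u^1,\dots,u^n$ on $X'$ with $D_{I_a}(u^b)=\delta_{ab}$. Let $u^0$ be the basic cycle on $X$. Apply Theorem \ref{poly} to these $n+1$ cycles, with a common $D$ and with $N>j_0+(n+1)D$. Form the square matrix whose $b$-th row is the average of
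\[
\big(L(u^b_S),\,D_{I_1}(u^b_S),\dots,D_{I_n}(u^b_S)\big)
\]
over the sets with $|S|=j$. Its determinant is a polynomial in $j$ of degree at most $(n+1)D$. By \eqref{stable} it vanishes for $j_0\le j\le N$. So it vanishes at $j=0$, which says that
\[
\sign\M^w_\kappa(X)=\sum_aL(u^a)\,D_{I_a}(u^0).
\]
For the basic cycle, $M_T^{(k)}$ is the product of $X^k$ and the space of ideal instantons of charge $\kappa-k$. By Lemma \ref{mu}(2) and (3), integration over $X^k$ turns $D_{I_a}(u^0)$ into the value of $D^w_X$ on a polynomial in $p$ and $\Omega$. This polynomial depends only on $I_a$ and $b_2$. The numbers $L(u^a)$ depend only on $X'$, so this case is proved.

\emph{General case:} By Theorem \ref{poly} and Lagrange interpolation, $\sign\M^w_\kappa(X)$ is a universal linear combination of the numbers $\sign\M^w_\kappa(X\#m\CP)$ with $d<m\le3d+1$. Apply Case 1 to these, and then the blowup formula for the Donaldson invariants.

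Monomials of other degrees contribute nothing and can be omitted. Finally, the coefficients solve a system of linear equations with rational coefficients, so they can be chosen rational.
\end{proof}

\begin{cor}
If all the invariants $D^w_X(p^a\Omega^b)$ vanish, then all the spaces $\M^w_\kappa(X)$ have signature $0$.
\end{cor}

\section{Modularity and examples}

\begin{thm}\label{modular}
Let $X$ and $w$ be as in Theorem \ref{univ}. Assume that $X$ has simple type, and that all its basic classes satisfy $K_i^2=2e+3\sigma$. If $\M^w_\kappa(X)$ has dimension $4t$, then
\begin{equation}\label{coeff}
\sign\M^w_\kappa(X)=(-1)^t\,\DD^w_X(0)\operatorname{Coeff}_{x^t}
\left[\frac{\varphi(x^4)^{10\chi+\sigma}}{\varphi(x)^{8\chi}\,\varphi(x^2)^{2\chi+\sigma}}\right].
\end{equation}
Equivalently, \eqref{introC} holds. In particular the generating function of the signatures is a modular function for a congruence subgroup of $SL(2,\Z)$.
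\end{thm}

\subsection{Elliptic surfaces}
Let $E(n)$, $n\ge2$, be a simply connected minimal elliptic surface with $\chi=n$, with a section and with irreducible fibres. Let $f$ be the class of a fibre.

\begin{prop}\label{elliptic}
Let $X$ be the blowup of $E(n)$ in $m$ points, and let $w$ be the pullback of a divisor class with $wf$ odd. With the complex orientations, $\DD^w_X(0)=1$ and \eqref{coeff} holds.
\end{prop}

\begin{proof}
Fix a bound for $t$. Take a polarization of $E(n)$ close to $f$, on which $w$ has odd degree. Let $G_t$ be the Gieseker moduli space of rank $2$ sheaves with $c_1=w$, of complex dimension $2t$. Its points are the torsion-free sheaves which are stable on the generic fibre. It is smooth and birational to $E(n)^{[t]}$ \cite[Thm.~1.1]{Br}.

By the Grothendieck--Riemann--Roch theorem, the canonical class of $G_t$ is $2(n-2)\mu(f)$. This class is nef, because $\mu$ of every polarization in the chamber is nef \cite{Li}. The canonical class of $E(n)^{[t]}$ is nef as well. Birational smooth minimal models have the same Hodge numbers \cite{I}. So by \eqref{hilb}, the number $(-1)^t\sign G_t$ is the coefficient of $x^t$ in $\varphi(x)^{-8n}\varphi(x^2)^{-2n}$.

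Now blow up, with polarizations of odd degree close to the pullback. Stable sheaves are still stable on the generic fibre, where the canonical bundle is trivial. So they are unobstructed, and the Gieseker spaces are smooth. Increasing $\kappa$ by $1$ increases $t$ by $2$, so we put $q=x^2$. By the blowup formula for Hodge polynomials (\cite{LQ}; see also \cite[Rem.~3.2]{Go}), each blowup multiplies the generating function of the signatures by
\[
\varphi(q)^{-2}\sum_{j\in\Z}(-1)^jq^{j^2}=\varphi(q^2)^{-1}.
\]

For a Hodge metric in this class all instantons are irreducible and regular, so it can be used to compute $\sign\M^w_\kappa(X)$. The Uhlenbeck space is a projective variety, and the Gieseker space maps onto it \cite{Li}, \cite{Mo}. When all Gieseker spaces are smooth of the expected dimension, Baranovsky \cite[\S3]{Ba} shows that this map is semismall, with irreducible fibres. He deduces that the generating function for the Hodge polynomials of the Gieseker spaces is the product of two factors. One is the generating function for the intersection cohomology of the Uhlenbeck spaces, and the other is that for the Hilbert schemes of $X$. His assumption on the canonical class is used only to obtain smoothness.

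The Hodge index theorem holds for intersection cohomology \cite{MSS}. So we have to divide by $\varphi(q)^\sigma\varphi(q^2)^{-2n}$. It follows that $(-1)^t\sign\M^w_\kappa(X)$ is the coefficient of $x^t$ in
\[
\varphi(x)^{-8n}\,\varphi(x^2)^{-2n-\sigma}\,\varphi(x^4)^{2n-m}.
\]
As $\sigma=-8n-m$, this is the series in \eqref{coeff}.

By \cite{FS2} and the blowup formula,
\[
\DD^w_X(\alpha)=\pm e^{\alpha^2/2}\cosh^{n-2}(f\alpha)\prod_i\cosh(E_i\alpha).
\]
In the complex orientation the sign is $+$, since the top powers of the nef class $\mu(\alpha)$ are nonnegative when $\alpha$ is the polarization.
\end{proof}

\begin{proof}[Proof of Theorem \ref{modular}]
The manifolds $X_m=X\#m\CP$ satisfy the same hypotheses as $X$, and $\DD^w_{X_m}(0)=\DD^w_X(0)$. For large $m$ there is a blowup $X'$ of $E(\chi)$ with the same $b_\pm$ as $X_m$. It also satisfies the hypotheses. Let $w'$ be the class of a section, or this class plus $f$, chosen so that $w'^2\equiv w^2$ modulo $4$.

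The value of $\Delta^be^{\alpha^2/2+K\alpha}$ at $\alpha=0$ depends only on $b$, $b_2$ and $K^2$. So \eqref{moments} and $\DD^{w'}_{X'}(0)=1$ give
\[
D^w_{X_m}(p^a\Omega^b)=\DD^w_X(0)\,D^{w'}_{X'}(p^a\Omega^b).
\]
Theorem \ref{univ} and Proposition \ref{elliptic} now prove \eqref{coeff} for $X_m$, for all large $m$. The right side of \eqref{coeff} is a polynomial in $m$. So is the left side, by Theorem \ref{poly}. Hence \eqref{coeff} holds for $m=0$.

With $x=q^{1/2}$, the eta quotient in \eqref{introC} is $q^{(14\chi+\sigma)/24}$ times the series in \eqref{coeff}. As $t/2=\kappa-3\chi/4$ and $e=4\chi-\sigma$, we obtain \eqref{introC}. The eta quotient has weight $0$, and its part $[\ ]_w$ is a linear combination of its values at $\tau$ and $\tau+1$.
\end{proof}

\subsection{The first coefficients}
Put $c=\DD^w_X(0)$. In dimensions $0$, $4$ and $8$, Theorem \ref{modular} gives the signatures
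\[
c,\qquad-8\chi\,c,\qquad(32\chi^2+14\chi+\sigma)\,c .
\]
The second can be checked directly. In dimension $4$ the moduli space is a closed manifold, and the index theorem for families gives
\[
p_1(TM)=\mu\big(8\chi p-\tfrac83(2\kappa p+\Omega)\big).
\]
Here $4\kappa=2+3\chi$, and by \eqref{moments} we have $D^w_X(p)=2c$ and $D^w_X(\Omega)=(b_2+2e+3\sigma)c=(12\chi-2)c$. So $p_1(TM)[M]=-24\chi c$, as required.

\begin{rem}
\begin{enumerate}
\item Theorem \ref{modular} applies to all simply connected elliptic surfaces with $p_g>0$. It also applies to the homotopy $K3$ surfaces of Gompf and Mrowka, infinitely many of which have no complex structure. Their Donaldson series are computed in \cite{FS2}, and all their basic classes have square $0$.

\item Multiply the eta quotient in \eqref{introC} by the factor $\eta(\tau)^\sigma\eta(2\tau)^{-2\chi}$, which accounts for the difference between the Uhlenbeck and Gieseker spaces. We obtain
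\[
\frac{\eta(2\tau)^\sigma}{\eta(\tau)^{2\chi}}\left(\frac{\eta(2\tau)^8}{\eta(\tau/2)^8}\right)^{\chi}.
\]
These are the factors in the formula which G\"ottsche extrapolated from rational and $K3$ surfaces \cite[Section 6]{Go}. There the Donaldson invariants are also raised to the power $\chi$. Theorem \ref{modular} shows that they enter linearly, through the single number $\DD^w_X(0)$.
\end{enumerate}
\end{rem}

\end{document}
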